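\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\B}{B}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\V}{V}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\QZ}{\mathbb{Q}/\mathbb{Z}}
\newcommand{\tG}{\widetilde{\Gamma}}
\newcommand{\tR}{\widetilde{R}}

\begin{document}
\title[Bogomolov multipliers of large exponent]{Bogomolov multipliers of almost quadratic exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20D15, 20J06, 14E08}
\keywords{Bogomolov multiplier, Schur multiplier, exponent, finite $p$-group, surface group}

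\begin{abstract}
\noindent
We disprove Moravec's conjecture that the exponent of the Bogomolov multiplier of a finite group divides the exponent of the group. For every prime $p$ and every $\varepsilon>0$ we construct finite $p$-groups $G$ whose Bogomolov multiplier, and hence also Schur multiplier, has exponent larger than $(\exp G)^{2-\varepsilon}$.
\end{abstract}
\maketitle

\section{Introduction}
\label{s:intro}

\noindent
Write a finite group as $G=F/R$ with $F$ free, and let $\K(F)$ denote the set of commutators of $F$. The {\it Schur multiplier} and the {\it Bogomolov multiplier} of $G$ are
$$\M(G)=([F,F]\cap R)/[F,R],\qquad \B_0(G)=([F,F]\cap R)/\langle \K(F)\cap R\rangle .$$
Both are functors of $G$, and the second is a quotient of the first. The dual of $\B_0(G)$ is the unramified Brauer group that obstructs Noether's problem for $G$ over $\mathbb{C}$, see \cite{Bog88,Mor12}.

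The exponent of $\M(G)$ is bounded by a function of $\exp G$ \cite{Mor07}, but little is known about how fast such a function has to grow. A conjecture attributed to Schur asserted that $\exp\M(G)$ divides $\exp G$. It fails for a group of exponent $4$ due to Bayes, Kautsky and Wamsley \cite{Bay74}, and for groups of exponents $5$ and $9$ due to Vaughan-Lee \cite{Vau20}. Further examples for $p=2,3,5$ appear in \cite{Vau21}. Vaughan-Lee notes there that all the known $p$-group counterexamples have $\exp\M(G)=p\cdot\exp G$, and he gives evidence that a group of exponent $8$ may have a multiplier of exponent $32$. Antony, Komma and Thomas conjectured that $\exp\M(G)$ divides $p\cdot \exp G$ for all finite $p$-groups, see \cite[Conjecture 3]{Tho20}.

For Bogomolov multipliers the following positive results are known.

\begin{theorem}[\cite{Mor19,Xin26}]
\label{t:known}
Let $G$ be a finite group. Then $\exp\B_0(G)$ divides $\exp G$ in each of the following cases:
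\begin{enumerate}
\item $G$ is metabelian, $4$-Engel, of exponent $4$, or nilpotent of class $\le 5$;
\item $G$ is a $p$-group of class $\le 2p-1$.
\end{enumerate}
\end{theorem}

Part (1) is due to Moravec, and part (2) is a recent result of Xing and Zheng. Both support a conjecture made by Moravec.

\begin{conjecture}[{\cite[Conjecture 1.3]{Mor19}}]
\label{c:moravec}
For every finite group $G$, $\exp\B_0(G)$ divides $\exp G$.
\end{conjecture}

We show that the conjecture fails for every prime, and by a wide margin.

\begin{theorem}
\label{t:main}
Let $p$ be a prime, let $k\ge 2$, and put $m=p^{2k-2\lfloor\log_2k\rfloor}$.
\begin{enumerate}
\item There is a finite group $G$ of exponent $p^k$ with $\exp\M(G)\ge m$.
\item There is a finite group $G$ of exponent $p^{k+1}$ with $\exp\B_0(G)\ge m$.
\item If $k\ge 6$, there is a finite group $G$ of exponent $p^k$ with $\exp\B_0(G)>p^k$.
\end{enumerate}
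In particular, for every $\varepsilon>0$ there are finite $p$-groups $G$ of arbitrarily large exponent with $\exp\B_0(G)>(\exp G)^{2-\varepsilon}$.
\end{theorem}

The proof also shows, for every $p$, that Schur's conjecture fails in each exponent $p^k$ with $k\ge3$, and that the conjecture of Antony, Komma and Thomas fails in each exponent $p^k$ with $k\ge5$.

Moravec stated Conjecture \ref{c:moravec} together with its consequence that $\exp\M(G)$ divides $(\exp G)^2$. We neither prove nor disprove this weaker assertion. Theorem \ref{t:main} shows that, if it holds, the power $2$ is optimal for every prime, even for $\B_0(G)$.

Our groups are obtained by iterating the following constructions.

\begin{theorem}
\label{t:steps}
Let $e,m>1$ be powers of $p$. Suppose that some finite group of exponent dividing $e$ has an element of order $m$ in its Schur multiplier.
\begin{enumerate}[(a)]
\item There is a finite group $G$ with $\exp G\mid pe$ and $m\mid\exp\B_0(G)$.
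\item There is a finite group $G$ with $\exp G\mid p^2e$ and $p^3m\mid\exp\M(G)$.
\item For every power $q$ of $p$ with $1<q<e$, there is a finite group $G$ with $\exp G\mid p^2qe$ and $p^2q^2m\mid\exp\M(G)$.
\end{enumerate}
\end{theorem}

Here is the idea behind (b) and (c). On a central extension of a group of exponent $e$, the map $g\mapsto g^e$ is a class function with central values. This map underlies the upper bounds in \cite{Mor07,Vau21}. We go in the opposite direction: we first design a class function, and then build a group in which it is a power map. We work with quotients of surface groups; the examples in \cite{Bay74,Vau20} are of this kind, with genus two. The class function is pieced together from $q$-th roots of a central character. No single root need be invariant under conjugation, but a family of roots can be chosen equivariantly (Lemma \ref{l:stab}). Proposition \ref{p:glue} then merges the family into one power map. No machine computation is involved.

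\section{Preliminaries}
\label{s:prelim}

\noindent
Throughout, $p$ is a fixed prime. For a group $X$, let $X^p$ be the subgroup generated by the $p$-th powers, and let $\V(X)=X/X^p[X,X]$, regarded as a vector space over $\Fp$. A {\it line} is a one-dimensional subspace. We use the elementary fact that if $X_n\trianglelefteq\cdots\trianglelefteq X_1\trianglelefteq X$ and all the indices are powers of $p$, then the normal core of $X_n$ in $X$ has $p$-power index.

\subsection{Central extensions}

\begin{lemma}
\label{l:central}
Let $Z$ be a central subgroup of a finite group $H$. Then $Z\cap[H,H]$ is a homomorphic image of $\M(H/Z)$. If $Z\cap\K(H)=1$, it is a homomorphic image of $\B_0(H/Z)$.
\end{lemma}

\begin{proof}
Map a free group $F$ onto $H$, and let $R$ be the preimage of $Z$. Then $[F,F]\cap R$ maps onto $Z\cap[H,H]$. The kernel contains $[F,R]$, and it contains $\K(F)\cap R$ if $Z\cap\K(H)=1$.
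\end{proof}

Conversely, suppose that $G$ is a finite $p$-group and that $\M(G)$ has an element of order $m$. Decompose $\M(G)$ into cyclic factors, and factor all but a largest one out of a Schur cover. This gives a finite $p$-group $H$, a cyclic central subgroup $Z$ with $H/Z\cong G$, and an element $z\in Z\cap[H,H]$ of order $m$.

\subsection{Surface groups}

For $n\ge1$ put
$$\tG_n=\langle a_1,b_1,\ldots,a_n,b_n,t\mid t \hbox{ central},\ [a_1,b_1]\cdots[a_n,b_n]=t\rangle,\qquad \Gamma_n=\tG_n/\langle t\rangle .$$
The groups $\Gamma_n$ are called {\it surface groups}. We recall some standard facts about them. For every trivial module $\Lambda$ we have $\HH^2(\Gamma_n,\Lambda)\cong\Lambda$. The element $t$ has infinite order, and the class of the extension $\tG_n$ generates $\HH^2(\Gamma_n,\ZZ)$. The extension whose class is $d$ times this generator is obtained by writing $t^d$ for $t$ in the last relation. A subgroup $\Delta$ of finite index $d$ in $\Gamma_n$ is again a surface group. Since it corresponds to a covering of degree $d$, the restriction $\HH^2(\Gamma_n,\Lambda)\to\HH^2(\Delta,\Lambda)$ is multiplication by $d$.

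\begin{lemma}
\label{l:roots}
Let $X$ be a subgroup of finite index $d$ in $\tG_n$ with $t\in X$, and let $\mu\colon X\to\QZ$ be a homomorphism. Suppose that $q\ge1$ and $\theta\in\QZ$ satisfy $q\theta=\mu(t)$ and $d\theta=0$. Then there is a homomorphism $\nu\colon X\to\QZ$ with $q\nu=\mu$ and $\nu(t)=\theta$.
\end{lemma}

\begin{proof}
By the facts above, $X/[X,X]$ is the direct product of a free abelian group and a cyclic group of order $d$ generated by the image of $t$. Define $\nu$ separately on the two factors.
\end{proof}

\begin{lemma}
\label{l:lift}
Let $\pi\colon E\to K$ be an epimorphism of finite $p$-groups with $|\ker\pi|\le p^r$. Let $\Delta$ be a surface group and $\Delta_0$ a normal subgroup of index $p^r$. Then for every homomorphism $\varphi\colon\Delta\to K$ there is a homomorphism $\psi\colon\Delta_0\to E$ with $\pi\psi=\varphi|_{\Delta_0}$.
\end{lemma}

\begin{proof}
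We use induction on $r$, and may assume that $\ker\pi\neq1$. Choose $U\trianglelefteq E$ of index $p$ in $\ker\pi$, and a subgroup $\Delta_1\ge\Delta_0$ of index $p$ in $\Delta$. The extension $E/U\to K$ is central, so the obstruction to lifting $\varphi$ to $E/U$ lies in $\HH^2(\Delta,\Fp)$. It restricts to zero on $\Delta_1$. Hence $\varphi|_{\Delta_1}$ lifts to $E/U$, and induction applies to $\Delta_1$ and $E\to E/U$.
\end{proof}

\subsection{Wreath products}
\label{ss:wreath}

We need a variant of the Magnus embedding \cite{Mag39}. Let $X$ be a free group, and let $\delta\colon X\to Q$ and $\beta\colon X\to\Lambda$ be homomorphisms to additive abelian groups, with $Q$ finite. For a free generator $x$, let $D_x\colon Q\to\Lambda$ take the value $\beta(x)$ at $0$ and vanish elsewhere. Extend $x\mapsto(D_x,\delta(x))$ to a homomorphism $y\mapsto(D_y,\delta(y))$ from $X$ to $\Lambda\wr Q$. Thus $D_{yy'}(u)=D_y(u)+D_{y'}(u-\delta(y))$. It follows that for each $u\in Q$ the map $y\mapsto D_y(u)$ is a homomorphism on $\ker\delta$, and that for all $y\in X$ and $j\ge1$,
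\begin{equation}
\label{eq:D}
\sum_{u\in Q}D_y(u)=\beta(y),\qquad D_{y^j}(u)=\sum_{s=0}^{j-1}D_y(u-s\delta(y)).
\end{equation}

\section{Proofs of Theorems \ref{t:main} and \ref{t:steps}}
\label{s:proof}

\noindent
Assume the hypothesis of Theorem \ref{t:steps}. As explained after Lemma \ref{l:central}, there are a finite $p$-group $H_0$, a cyclic central subgroup $Z$, and an element $z\in Z\cap[H_0,H_0]$ of order $m$, such that $G_0=H_0/Z$ has exponent dividing $e$. Put $c=p^2|G_0|$, and choose an elementary abelian $p$-group $A$ with
\begin{equation}
\label{eq:A}
|A|\ge c\,p^{c+1}\quad\hbox{and}\quad |A|\ge p^2e^2m .
\end{equation}
Let $H=H_0\times A$ and $G=H/Z=G_0\times A$. The exponent of $G$ divides $e$.

Write $z$ as a product of commutators in $H$, and append a factor $[x,1]$ for each $x\in H$. For a suitable $n$ this defines an epimorphism
$$\sigma\colon\tG=\tG_n\to H,\qquad \sigma(t)=z .$$
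Put $\Gamma=\tG/\langle t\rangle$, $\tR=\sigma^{-1}(Z)$ and $R=\tR/\langle t\rangle$. Then $G=\Gamma/R$ acts on $\V(R)$ by conjugation. This notation is kept until the end of Subsection \ref{ss:enlarge}.

\subsection{Cyclic stabilizers}

For a free group in place of $\Gamma$, the next lemma comes from a familiar transfer argument. The factor $A$ lets us reduce to that case.

\begin{lemma}
\label{l:stab}
Let $g\in\Gamma\setminus R$, and let $o$ be the order of its image in $G$. Then the class of $g^o$ in $\V(R)$ has cyclic stabilizer in $G$. In particular, this class is non-zero.
\end{lemma}

\begin{proof}
The stabilizer $S$ contains the subgroup $C$ generated by the image of $g$. Suppose that $S$ is not cyclic. Then $N_S(C)$ is not cyclic either. For otherwise $C$ would be characteristic in $N_S(C)$, so $N_S(C)$ would be self-normalizing in the $p$-group $S$, and hence equal to $S$. Take a maximal cyclic subgroup of $N_S(C)$ containing $C$, and adjoin one further element of $N_S(C)$. We obtain a non-cyclic two-generator group $K$ with $C\trianglelefteq K\le S$. Note that $|K|\le c$.

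Write $K=F/N$ with $F$ free of rank two, and put $E=F/N^p[N,N]$. The kernel $\V(N)$ of $E\to K$ has order $p^{|K|+1}\le p^{c+1}$. Let $A_0$ be a complement of $K\cap A$ in $A$. Then $KA_0=K\times A_0$, and $|A_0|\ge p^{c+1}$ by \eqref{eq:A}. Let $\Delta$ and $\Delta_0$ be the preimages of $K\times A_0$ and $K$ in $\Gamma$. Applying Lemma \ref{l:lift} to $\Delta\to K\times A_0\to K$, we lift the natural map $\Delta_0\to K$ to a homomorphism $\psi\colon\Delta_0\to E$. It induces a $K$-equivariant map $\V(R)\to\V(N)$. So if $y\in F$ represents $\psi(g)$, the class of $y^o$ in $\V(N)$ is fixed by $K$.

For $J\le K$, let $F_J$ be the preimage of $J$ in $F$. If $\mathcal{X}$ is the Cayley graph of $K$, then $\V(F_J)$ is the space of $1$-cycles of $\mathcal{X}/J$ over $\Fp$. The transfer $\V(F_J)\to\V(N)$ sends a cycle to its full preimage in $\mathcal{X}$. As $J$ acts freely on $\mathcal{X}$, this is an isomorphism onto the fixed space $\V(N)^J$.

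The class of $y^o$ is the transfer of $y\in F_C$. Being fixed by $K$, it is also the transfer of some $w\in F$. By transitivity and injectivity, the transfer $\V(F)\to\V(F_C)$ sends $w$ to $y$. Factoring out $N$, we see that the transfer $K\to C/C^p$ is non-trivial on the image $\bar w$ of $w$. Let $j$ be the order of $\bar w$ modulo $C$. Since $C$ is normal in $K$ and $K$ centralizes $C/C^p$, the transfer of $\bar w$ is $(\bar w^j)^{|K:C|/j}C^p$. Therefore $j=|K:C|$ and $\bar w^j$ generates $C$. Hence $K=\langle\bar w\rangle$, a contradiction.

The last assertion follows because $G$ is not cyclic.
\end{proof}

\subsection{From Schur multipliers to Bogomolov multipliers}

\begin{proof}[Proof of Theorem \ref{t:steps} (a)]
The group $G^+=\Gamma/R^p[R,R]$ is finite of exponent dividing $pe$. Let $H^+$ be the image of $\tG$ in $G^+\times H$, and let $Z^+$ be the kernel of the projection of $H^+$ onto $G^+$. Then $Z^+\le1\times Z$ is central. The image $(1,z)$ of $t$ lies in $Z^+\cap[H^+,H^+]$ and has order $m$. By Lemma \ref{l:central} it suffices to show that $Z^+\cap\K(H^+)=1$.

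Suppose that $x,y\in\tG$ have commuting images in $G^+$. We must show that $\sigma(x)$ and $\sigma(y)$ commute. This is clear if $x\in\tR$. Otherwise let $o$ be the order of the image of $x$ in $G$. Both $x$ and $y$ fix the class of $x^o$ in $\V(R)$. By Lemma \ref{l:stab} their images generate a cyclic subgroup of $H/Z$, so $\sigma(x)$ and $\sigma(y)$ commute.
\end{proof}

\subsection{Prescribing power maps}

We first show that $p^2$-th powers can single out any line, whatever the number of generators. The polynomial $P$ below is a relative transfer of a norm. The orbit count that makes it vanish is the one behind the Brauer homomorphism.

\begin{lemma}
\label{l:detect}
Let $F$ be a free group of finite rank, $N_1=F^p[F,F]$ and $N=N_1^p\gamma_p(N_1)$. Write $\bar x$ for the image of $x\in F$ in $\V(F)$. For every non-zero $v\in\V(F)$ there is a homomorphism $\alpha_v\colon N\to\Fp$ such that, for all $x\in F$,
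$$\alpha_v(x^{p^2})=\begin{cases} j&\hbox{if }\bar x=jv\hbox{ with }j\in\Fp,\\ 0&\hbox{if }\bar x\notin\langle v\rangle.\end{cases}$$
\end{lemma}

\begin{proof}
Choose a linear form $\beta$ on $\V(F)$ with $\beta(v)=1$, and let $U$ be its kernel. Apply Subsection \ref{ss:wreath} to the maps $x\mapsto\bar x$ and $x\mapsto\beta(\bar x)$ on $F$. For $y\in N_1$ put
$$P(y)=\sum_{u\in U}\ \prod_{s\in\Fp}D_y(u+sv).$$
We evaluate $P(x^p)$ using \eqref{eq:D}. If $\bar x=0$, then $D_{x^p}=0$, so $P(x^p)=0$. If $\bar x=jv\ne0$, then all $p$ factors belonging to $u$ are equal to $\sum_sD_x(u+sv)$. By Fermat's theorem so is their product, and summing over $u$ gives $P(x^p)=\beta(\bar x)=j$. Finally let $\bar x\notin\langle v\rangle$. The function $u\mapsto\prod_sD_{x^p}(u+sv)$ on $\V(F)$ is invariant under translation by $v$ and by $\bar x$. As a function on $\V(F)/\langle v\rangle\cong U$, it is therefore constant on the cosets of a subgroup of order $p$. Hence $P(x^p)=0$.

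The group $N_1$ is free. So for each $u\in U$ there is a homomorphism $\rho_u$ from $N_1$ to the upper unitriangular group $\mathrm{UT}_{p+1}(\Fp)$ such that $\rho_u(y)$ has superdiagonal entries $D_y(u+sv)$, $s=0,\ldots,p-1$. The centre of $\mathrm{UT}_{p+1}(\Fp)$ is the $p$-th term of its lower central series, and we identify it with $\Fp$ through the corner entry. Since $(1+X)^p=1+X^p$ for any matrix $X$ over $\Fp$, the $p$-th power of an element of this group is central and equals the product of its superdiagonal entries. Thus $\rho_u$ maps $N$ to $\Fp$, and $\alpha_v=\sum_u\rho_u|_N$ satisfies $\alpha_v(x^{p^2})=P(x^p)$.
\end{proof}

The next lemma turns information modulo $p$ into information modulo $q$.

\begin{lemma}
\label{l:average}
Let $q>1$ be a power of $p$ and $Q=(\ZZ/q\ZZ)^2$. There is a function $\omega\colon Q\to\ZZ$ whose averages
$$\omega_d(u)=\frac1q\sum_{s=0}^{q-1}\omega(u+sd),\qquad u\in Q,\quad d=(d_1,d_2)\in Q,$$
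have the following properties:
\begin{enumerate}[(a)]
\item $\omega_d(u)$ is always an integer;
\item if $p\nmid d_1$ and $p\mid d_2$, then $\omega_d(u)=1$;
\item if $p\mid d_1$ and $p\nmid d_2$, then $\omega_d(u)\in\{0,q\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The characters of $Q$ are the maps $\chi(u)=\xi_1^{u_1}\xi_2^{u_2}$, where $\xi_1,\xi_2$ are complex $q$-th roots of unity. Let $Y$ be the set of those with $\xi_2\in\langle\xi_1^p\rangle$, and put $\omega=\sum_{\chi\in Y}\chi$. Then
$$\omega_d=\sum_{\chi\in Y,\ \chi(d)=1}\chi .$$
Both sums run over Galois-stable sets of characters, so their values are integers. In case (b), $\chi(d)=1$ implies $\xi_1\in\langle\xi_2^p\rangle$, and for $\chi\in Y$ this forces $\chi=1$. In case (c), $\chi(d)=1$ implies $\chi\in Y$. So $\omega_d$ is the regular character of the group $Q/\langle d\rangle$, which has order $q$.
\end{proof}

\begin{proposition}
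\label{p:glue}
Let $W$ be a finite abelian $p$-group and $q>1$ a power of $p$. For each line $\ell$ of $W/pW$, let $f_\ell\colon W\to\frac1q\ZZ/\ZZ$ be a homomorphism. Suppose that either
$$\hbox{\rm (i)}\quad q=p\hbox{ and }L=p^2,\qquad\hbox{or}\qquad\hbox{\rm (ii)}\quad L=p^2q .$$
Then there are a finite $p$-group $E$, an epimorphism $\pi\colon E\to W$, and a homomorphism $\lambda\colon\langle x^L\mid x\in E\rangle\to\frac1q\ZZ/\ZZ$ such that
$$\lambda(x^L)=f_\ell(\pi(x))\quad\hbox{whenever }\pi(x)+pW\hbox{ spans }\ell .$$
In case (i) we also have $\lambda(x^L)=0$ whenever $\pi(x)\in pW$.
\end{proposition}

\begin{proof}
Choose a free group $F$ and an epimorphism $\varphi\colon F\to W$ that identifies $\V(F)$ with $W/pW$. Let $N$ be as in Lemma \ref{l:detect}. It is a free group, and it is normal of $p$-power index in $F$. For each line $\ell$ fix a generator $v_\ell$, and write $\alpha_\ell=\alpha_{v_\ell}$. We first construct $\lambda$ on a subgroup $N_0$ of $F$.

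In case (i), take $N_0=N$ and $\lambda(y)=\sum_\ell\alpha_\ell(y)f_\ell(v_\ell)$. By Lemma \ref{l:detect} this has the required values on $L$-th powers.

In case (ii), fix a line $\ell$. Choose a homomorphism $\beta'\colon F\to\ZZ$ with $f_\ell(\varphi(x))=\beta'(x)/q+\ZZ$ for all $x$. We have $\beta'(N)\le p^2\ZZ$, so $\beta=\beta'/p^2$ is a homomorphism $N\to\ZZ$, and $\beta(x^{p^2})=\beta'(x)$. Choose also a homomorphism $\delta\colon N\to Q=(\ZZ/q\ZZ)^2$ whose reduction modulo $p$ is
$$\Bigl(\alpha_\ell,\ \sum_{\ell'\ne\ell}\alpha_{\ell'}\Bigr).$$
Apply Subsection \ref{ss:wreath} to $\delta$ and $\beta$. With $\omega$ as in Lemma \ref{l:average}, define a homomorphism on $N_\ell=\ker\delta$ by
$$\lambda_\ell(y)=\frac1{q^2}\sum_{u\in Q}D_y(u)\,\omega(u)+\ZZ\ \in\ \tfrac1{q^2}\ZZ/\ZZ .$$
Let $x\in F$ and $y=x^{p^2}$. Then $x^L=y^q\in N_\ell$, and \eqref{eq:D} gives
$$\lambda_\ell(x^L)=\frac1q\sum_{u\in Q}D_y(u)\,\omega_{\delta(y)}(u)+\ZZ .$$
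This lies in $\frac1q\ZZ/\ZZ$ by Lemma \ref{l:average} (a). If $\bar x$ spans $\ell$, then part (b) of that lemma applies to $\delta(y)$, and $\lambda_\ell(x^L)=\beta(y)/q+\ZZ=f_\ell(\varphi(x))$. If $\bar x$ spans another line, then part (c) applies, and $\lambda_\ell(x^L)=0$. So $\lambda=\sum_\ell\lambda_\ell$, defined on $N_0=\bigcap_\ell N_\ell$, has the required values on $L$-th powers.

In both cases $\ker\lambda\trianglelefteq N_0\trianglelefteq N\trianglelefteq F$, and all the indices are powers of $p$. Let $E$ be the quotient of $F$ by the intersection of $\ker\varphi$ with the core of $\ker\lambda$. Then $E$ is a finite $p$-group, and $\varphi$ and $\lambda$ induce the desired maps.
\end{proof}

\subsection{Enlarging the Schur multiplier}
\label{ss:enlarge}

\begin{proof}[Proof of Theorem \ref{t:steps} (b) and (c)]
For (b) put $q=p$ and $L=p^2$. For (c) put $L=p^2q$. In both cases $q$ divides $e$, and we need a finite group of exponent dividing $Le$ whose Schur multiplier has an element of order $Lqm$.

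\smallskip\noindent
{\it Step 1: an equivariant family of roots.}
Embed $Z$ in $\QZ$, and let $\mu\colon\tR\to\QZ$ be the restriction of $\sigma$. Then $\mu$ is invariant under conjugation by $\tG$, and $\mu(t)$ has order $m$. By \eqref{eq:A}, $Lqm$ divides $|G|$. So Lemma \ref{l:roots} gives a homomorphism $\nu\colon\tR\to\QZ$ with
$$Lq\,\nu=\mu .$$
Its image is a finite $p$-group, and $\nu(t)$ has order $Lqm$ because $m>1$.

Call a line of $\V(R)$ {\it good} if its stabilizer in $G$ is cyclic. Since $G$ is a $p$-group, the stabilizer of a line is also the stabilizer of each non-zero vector on it. We claim that there are homomorphisms $\nu_\ell\colon\tR\to\QZ$, indexed by the good lines, such that
\begin{equation}
\label{eq:family}
q\nu_\ell=\mu,\qquad\nu_\ell(t)=L\nu(t),\qquad\nu_{\tau\ell}(\tau h\tau^{-1})=\nu_\ell(h)\quad(\tau\in\tG,\ h\in\tR).
\end{equation}

Take one line $\ell$ from each orbit of good lines, and let $X\ge\tR$ be its stabilizer in $\tG$. The group $\sigma(X)$ is cyclic modulo $Z$, hence abelian. Therefore $\mu$ extends to a homomorphism $X\to\QZ$. The index of $X$ is a multiple of $|G|/e$, and so, by \eqref{eq:A}, of the order $qm$ of $L\nu(t)$. By Lemma \ref{l:roots}, the extension of $\mu$ is $q$ times a homomorphism $X\to\QZ$ that sends $t$ to $L\nu(t)$. Let $\nu_\ell$ be the restriction of that homomorphism to $\tR$. It is invariant under conjugation by $X$. Hence the last equation in \eqref{eq:family} defines $\nu_{\tau\ell}$ unambiguously. The first two equations hold along the whole orbit, because $\mu$ is invariant and $t$ is central. This proves the claim.

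Let $W=R/R^q[R,R]$, so that $W/pW=\V(R)$. For a good line $\ell$, the homomorphism $\nu_\ell-L\nu$ vanishes on $t$ and is annihilated by $q$. It therefore induces a homomorphism $f_\ell\colon W\to\frac1q\ZZ/\ZZ$. For all other lines put $f_\ell=0$. Let $E$, $\pi$ and $\lambda$ be given by Proposition \ref{p:glue}. We note that
\begin{equation}
\label{eq:rest}
\frac ep\,\lambda(x^L)=0\quad\hbox{whenever }\pi(x)\in pW .
\end{equation}
In (b) this follows from the last assertion of the proposition. In (c) it holds because $q$ divides $e/p$.

\smallskip\noindent
{\it Step 2: adding handles.}
Let $|\ker\pi|=p^r$ and $\Pi=\tG_{n+r}$. Let $\kappa\colon\Pi\to\tG$ kill the $2r$ new generators and fix the others, including $t$. Let $\epsilon\colon\Pi\to\Fp^r$ send $a_{n+1},\ldots,a_{n+r}$ to a basis and all other generators to $0$. Put
$$\Pi_1=\kappa^{-1}(\tR),\qquad\Pi_0=\Pi_1\cap\ker\epsilon .$$
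These are normal subgroups of $p$-power index in $\Pi$. They contain $t$, and $|\Pi_1:\Pi_0|=p^r$. Apply Lemma \ref{l:lift} to the surface group $\Pi_1/\langle t\rangle$. We get a homomorphism $\psi\colon\Pi_0\to E$ such that $\psi(t)=1$ and $\pi\psi(h)$ is the class of $\kappa(h)$ in $W$ for all $h\in\Pi_0$.

Let $T$ be the subgroup of $\Pi$ generated by $t$ and all $g^{Le}$ with $g\in\Pi$. It is normal in $\Pi$. Every $e$-th power lies in $\Pi_0$, so $T\le\Pi_0$ and $\psi(T)$ is contained in the domain of $\lambda$. We can thus define a homomorphism
$$\eta\colon T\to\QZ,\qquad\eta(h)=\nu(\kappa(h))+\lambda(\psi(h)).$$
The element $\eta(t)=\nu(t)$ has order $Lqm$.

\smallskip\noindent
{\it Step 3: $\eta$ is invariant under conjugation by $\Pi$.}
It is enough to check this on the generators of $T$, that is, to show that $g\mapsto\eta(g^{Le})$ is a class function on $\Pi$. Let $o$ be the order of the image of $\kappa(g)$ in $G$.

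Suppose that $o>1$. Then $h=g^o$ lies in $\Pi_0$. By Lemma \ref{l:stab}, the class of $\kappa(h)$ in $\V(R)$ spans a good line $\ell$. Hence
$$\eta(g^{Le})=\frac eo\Bigl(L\nu(\kappa(h))+\lambda(\psi(h)^L)\Bigr)=\frac eo\,\nu_\ell(\kappa(h)).$$
By \eqref{eq:family}, this does not change when $g$ is conjugated.

Suppose that $o=1$. Then $\kappa(g)\in\tR$, $g^p\in\Pi_0$ and $\pi\psi(g^p)\in pW$. By \eqref{eq:rest},
$$\eta(g^{Le})=Le\,\nu(\kappa(g))+\frac ep\,\lambda(\psi(g^p)^L)=\frac eq\,\mu(\kappa(g)),$$
which again does not change when $g$ is conjugated.

\smallskip\noindent
{\it Step 4: the finite quotient.}
By Step 3, $[T,\Pi]\le\ker\eta$. In particular $\ker\eta$ is normal in $\Pi$. Let $J$ be the core in $\Pi$ of
$$\{h\in\Pi_0\mid\nu(\kappa(h))=0,\ \psi(h)=1\}.$$
Then $\Pi/J$ is a finite $p$-group, and $T\cap J\le\ker\eta$. Put $H^*=\Pi/(J\ker\eta)$, and let $Z^*$ be the image of $T$ in $H^*$. The subgroup $Z^*$ is central. It is isomorphic to $T/\ker\eta$, since $T\cap(J\ker\eta)=(T\cap J)\ker\eta=\ker\eta$. So the image of $t$ is an element of order $Lqm$ in $Z^*\cap[H^*,H^*]$. The exponent of $H^*/Z^*$ divides $Le$, and Lemma \ref{l:central} completes the proof.
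\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem \ref{t:main}]
Call a pair $(k,j)$ of positive integers {\it attained} if some finite group of exponent dividing $p^k$ has an element of order $p^j$ in its Schur multiplier. The group $C_{p^k}\times C_{p^k}$ shows that $(k,k)$ is attained. If $(k,j)$ is attained, then by Theorem \ref{t:steps} (b) and (c) so are
\begin{equation}
\label{eq:moves}
(k+2,\ j+3)\qquad\hbox{and}\qquad(k+i+2,\ j+2i+2)\quad\hbox{for }1\le i\le k-1 .
\end{equation}
Only upper bounds on the exponents of our groups are needed. Indeed, $G$ is a retract of $G\times C_{p^k}$, so each multiplier of $G$ embeds in the corresponding multiplier of the product.

For (1) we show by induction that $(k,2k-2\lfloor\log_2k\rfloor)$ is attained for all $k\ge2$. For $k=2,3,4$ the pairs are $(2,2)$, $(3,4)$ and $(4,4)$, and $(3,4)$ is obtained from $(1,1)$ by \eqref{eq:moves}. Let $k\ge5$, and put $k_0=\lfloor k/2\rfloor$ and $i=k-k_0-2$. Then $k_0\ge2$ and $1\le i\le k_0-1$. By induction and \eqref{eq:moves}, $(k,j)$ is attained for
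$$j=2k_0-2\lfloor\log_2k_0\rfloor+2i+2=2k-2\lfloor\log_2k\rfloor .$$
This proves (1), and (2) follows from Theorem \ref{t:steps} (a).

Starting from $(1,1)$ and $(2,2)$ and using only the first move in \eqref{eq:moves}, we find that $(k,k+\lfloor(k-1)/2\rfloor)$ is attained for all $k\ge1$. Hence $(k,k+1)$ is attained for $k\ge3$, and $(k,k+2)$ is attained for $k\ge5$. These are the two assertions made after Theorem \ref{t:main}. Finally, for $k\ge6$ we apply Theorem \ref{t:steps} (a) to the pair $(k-1,k+1)$ and obtain (3).
\end{proof}

For small primes one can start instead from the groups in \cite{Bay74,Vau20}, for which $(\exp G,\exp\M(G))$ is $(4,8)$, $(9,27)$ and $(5,25)$. Parts (b) and (a) of Theorem \ref{t:steps} then give counterexamples to Conjecture \ref{c:moravec} of exponents $2^5$, $3^5$ and $5^4$.

\end{document}
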